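\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}

\newcommand{\etal}{\textit{et al.}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\done}{\textsf{done}}
\newcommand{\unseen}{\textsf{unseen}}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1.}}

\newtheorem{observation}{Observation}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\title{On the Approximability of Constrained Forest Problems\\
in Vertex-Weighted Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{constrained forest} problem (Goemans and Williamson, SIAM J.\ Comput.\ 1995) asks for a cheapest subgraph that has an edge across every cut selected by a proper function. We prove that on planar graphs all such problems have a polynomial-time approximation scheme, even when the weights are on the vertices and the function is available only through an oracle. The best ratios known for this class were $2$ for edge weights and $2.4$ for vertex weights. Our algorithm is deterministic and takes $n^{O(1/\eps^3)}$ time, up to a factor polynomial in the bit length of the weights. It also yields a scheme for hitting all non-null cycles of a planar graph labeled by any abelian group. The result does not extend from proper to uncrossable functions unless P${}={}$NP.
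\end{abstract}

\section{Introduction}

The \emph{constrained forest} problem asks for a minimum-weight subgraph of a graph $G=(V,E)$ that contains an edge leaving $A$ for every set $A\subseteq V$ with $f(A)=1$. The function $f\colon 2^V\to\{0,1\}$ is required to be \emph{proper}, meaning that
\[
f(\emptyset)=0,\qquad f(A)=f(V\setminus A),\qquad f(A\cup B)\le\max\{f(A),f(B)\}
\]
for all disjoint $A,B\subseteq V$. Goemans and Williamson~\cite{gw95} introduced this formulation to treat many network design problems at once. Among them are Steiner tree, Steiner forest, $T$-join, point-to-point connection (each component must contain as many sources as destinations), and partition into trees whose sizes are divisible by a given number. Extending work of Agrawal \etal~\cite{akr95}, they gave a single $2$-approximation algorithm for the whole class with edge weights.

\subsection{Related Work}

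Planarity is known to help for individual members of the class. With edge weights, Borradaile \etal~\cite{bkm09} gave a polynomial-time approximation scheme (PTAS) for Steiner tree, and Bateni \etal~\cite{bhm11} gave one for Steiner forest, later made efficient by Eisenstat \etal~\cite{ekm12}. A recent embedding theorem of Le~\cite{le26} gives schemes for further edge-weighted problems that can be solved in time single-exponential in the treewidth. For a general proper function, however, the best planar ratio has remained $2$; see the table in~\cite{cev21}.

Vertex weights are more general, and harder. In arbitrary graphs the right ratio is logarithmic~\cite{kr95}. For planar graphs and any proper function, Demaine \etal~\cite{dhk14} obtained ratio $6$. Moldenhauer~\cite{m13} improved their analysis to $3$ for Steiner forest, and Berman and Yaroslavtsev~\cite{by12} reached $2.4$, the best bound that we know of. The last two papers also relate these problems to the planar feedback problems of~\cite{gw98}, of which ordinary feedback vertex set has a PTAS~\cite{cckmm16}. Byrka \etal~\cite{blmsu20} gave a PTAS for Steiner tree with the special vertex weights that arise from map graphs. They also showed that subset spanners, a standard tool for edge weights, need not exist for vertex weights.

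\subsection{Results}

We give a PTAS for the entire class. In Section~\ref{sec:improve} we show how to turn any solution $L$ into one of weight at most $\opt+O(\delta)\,w(L)$, in time $n^{O(1/\delta^3)}$. In Section~\ref{sec:approx} we iterate this step to obtain the scheme, and we apply it to edge weights and to feedback problems. Section~\ref{sec:hard} shows that properness cannot be weakened to the other standard assumption on $f$.

Several of our ingredients are borrowed. Our dynamic program restricts that of Dreyfus and Wagner~\cite{dw71} to intervals of terminals. Erickson \etal~\cite{emv87} did this for terminals on one face, and Klein and Marx~\cite{km14} used unions of few intervals along a known solution. Cycles that are light compared with what they enclose are used in the schemes for multiway cut~\cite{bhkm12} and bisection~\cite{fkm15}. Merging components so that only polynomially many partitions matter is the plan of~\cite{bhm11}, and repeating an improvement step is the bootstrapping of~\cite{bdhm16}. We add an order on the terminals that is derived from a flow, and a relabeling rule that keeps the number of states polynomial without any knowledge of the structure of $f$.

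\section{Preliminaries}\label{sec:prelim}

The input is a planar graph $G=(V,E)$ with $n$ vertices, nonnegative integer vertex weights $w$, and an oracle for a proper function $f$. A \emph{solution} is a set $S\subseteq V$ such that $G[S]$ has an edge leaving $A$ whenever $f(A)=1$. Every superset of a solution is a solution. We write $\opt$ for the least weight of a solution. Running times count an oracle call as one step, and omit a factor polynomial in the bit length of the weights.

A set $A$ is \emph{neutral} if $f(A)=0$. A vertex $v$ is a \emph{terminal} if $\{v\}$ is not neutral, and $T$ is the set of terminals.

\begin{lemma}\label{lem:neutral}
(a) If $D$ is neutral and disjoint from $A$, then $f(A\cup D)=f(A)$. In particular, $f(A)=f(A\cap T)$ for all $A$.

(b) A set $S$ is a solution if and only if $T\subseteq S$ and every component of $G[S]$ is neutral.
\end{lemma}
\begin{proof}
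(a) If $A$ is neutral, so is $A\cup D$. If $A\cup D$ is neutral, so is its complement. Adding $D$ to that complement shows that $V\setminus A$, and hence $A$, is neutral.

(b) The sets left by no edge of $G[S]$ are exactly the unions of components of $G[S]$ and single vertices outside $S$. All of them are neutral if and only if those components and vertices are.
\end{proof}

If a solution exists, each component of $G$ is neutral, and by part~(a) the restriction of $f$ to it is proper. So we assume that $G$ is connected.

All plane graphs are simple and drawn on the sphere, and faces are open sets. The \emph{radial graph} $R(H)$ of a plane graph $H$ has a node for every vertex and every face of $H$, and one edge between each face and each vertex on its boundary. We draw these edges inside the faces, so that $H\cup R(H)$ is a plane graph.

The \emph{contour} of a plane tree is a closed curve that runs around the tree, very close to it. After fixing a starting point next to the root, we obtain the \emph{preorder}, which lists the vertices in the order in which the contour first passes them. A \emph{break} in a sequence of labeled items is a pair of consecutive items with different labels.

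\begin{lemma}\label{lem:contour}
Consider a subgraph $\Gamma$ of a plane graph and a family of vertex-disjoint trees in the same plane graph. Suppose that some vertices of the trees are labeled, and that labeled vertices in the same face of $\Gamma$ have equal labels. List the labeled vertices of each tree in preorder. These lists have at most $2|E(\Gamma)|+2|V(\Gamma)|$ breaks in total.
\end{lemma}
\begin{proof}
A contour crosses $\Gamma$ only where an edge of $\Gamma$ that is not in the tree leaves a vertex of the tree. This happens at most once for each end of each edge. A vertex outside $\Gamma$ lies in the same face as the point where the contour first passes it. Hence there are at most $2|E(\Gamma)|$ breaks if we omit the vertices of $\Gamma$. Putting one of them back adds at most two.
\end{proof}

We will also need the padded decomposition theorem for planar graphs, applied to balls of radius one. Distances count edges, and are measured in the whole graph.

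\begin{lemma}[\cite{kpr93}; see also~\cite{ft03}]\label{lem:kpr}
For every planar graph and every $\delta\in(0,1)$ there is a random partition of the vertices with the following properties. Any two vertices in the same part are at distance at most $\Delta=O(1/\delta)$. For each vertex $v$, with probability at least $1-\delta$, all neighbors of $v$ lie in the part of $v$.
\end{lemma}

\section{Improving a given solution}\label{sec:improve}

Throughout this section $L$ is a known solution, and $1/\delta\ge2$ is an integer. Our goal is a solution of weight at most $\opt+9\delta\,w(L)$.

Here is an outline. We first look for light sets of vertices that enclose a heavy part of $L$. We buy such sets and split the instance along them. When the splitting stops, $L$ can send a flow to a root through the radial graph, with the weights as capacities. The capacities force a typical flow path to meet any light set in only a few vertices. We use these paths to order the components of $L$, and we order the terminals within a component along its contour.

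We then run a dynamic program whose states assign labels to the terminals, with few breaks in this order. A label says which partial component is responsible for the terminal. The true partial components of a good solution may have many breaks, because small finished components can be scattered between them. But finished components are neutral, and by Lemma~\ref{lem:neutral}(a) it does not matter who is responsible for a neutral set. The main step of the analysis is to hand out neutral sets so that almost all breaks disappear.

\subsection{Splitting the instance}

If $G[X]$ is connected, we obtain an instance $G/X$ by contracting $X$ to a new vertex of weight zero and deleting loops and parallel edges. The value of a set is the value of $f$ on its preimage, which defines a proper function. For a solution $S$ of $G$, let $S/X$ consist of $S\setminus X$ and the new vertex. This is a solution of $G/X$, since the preimages of its components are the components of the solution $S\cup X$.

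\begin{lemma}\label{lem:split}
Let $V$ be partitioned into sets $I,Z,W$, where $G[Z]$ is nonempty and connected and no edge joins $I$ to $W$. Let $G_1=G/(Z\cup W)$ and $G_2=G/(Z\cup I)$. Then $\opt(G_1)+\opt(G_2)\le\opt(G)$. If $S_1$ and $S_2$ are solutions of $G_1$ and $G_2$, then $S=(S_1\cap I)\cup Z\cup(S_2\cap W)$ is a solution of $G$.
\end{lemma}
\begin{proof}
The two contracted sets are connected because $G$ is. Contracting an optimal solution proves the inequality. For the second claim, we may assume that $S_1$ and $S_2$ contain the new vertices. Clearly $T\subseteq S$. Let $K$ be the component of $G[S]$ that contains $Z$. Any other component is a component of $G_1[S_1]$ or $G_2[S_2]$, so it is neutral. Therefore $V\setminus K$ is a disjoint union of neutral sets, and $K$ is neutral too.
\end{proof}

Fix a root $r\in V$. We call $(G,L,r)$ \emph{shallow} if $R(G)$ carries a flow in which every $v\in L\setminus\{r\}$ sends $\delta w(v)$ units to $r$, and at most $w(u)$ units start at or pass through any vertex $u\in V\setminus\{r\}$. Face nodes and edges have unlimited capacity.

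For $Z\subseteq V\setminus\{r\}$, let $\ins(Z)$ be the set of vertices outside $Z$ that do not lie in the same face of $G[Z]$ as $r$. We call $Z$ \emph{cheap} if $G[Z]$ is connected and $w(Z)<2\delta\,w(L\cap\ins(Z))$.

\begin{lemma}\label{lem:cheap}
In polynomial time we can either verify that $(G,L,r)$ is shallow or find a cheap set.
\end{lemma}
\begin{proof}
Compute a maximum flow. If it does not meet all demands, a minimum cut gives sets $X\subseteq L\setminus\{r\}$ and $Z\subseteq V\setminus\{r\}$ such that $w(Z)<\delta w(X)$ and $Z$ meets every path of $R(G)$ from $X$ to $r$.

We claim that $X\subseteq Z\cup\ins(Z)$. Otherwise some curve from $X$ to $r$ avoids the drawing of $G[Z]$. It meets only faces of $G$, vertices outside $Z$, and edges with an end outside $Z$. Replacing each such edge by that end gives a walk in $R(G)$ that avoids $Z$, a contradiction.

Hence $w(Z)<\delta w(Z)+\delta w(L\cap\ins(Z))$, and so $w(Z)<2\delta w(L\cap\ins(Z))$. Two points in different faces of a plane graph are separated by one of its cycles. Thus $\ins(Z)$ is covered by the sets $\ins(Z')$, where $Z'$ ranges over the components of $G[Z]$. By averaging, one of these components is cheap.
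\end{proof}

\begin{lemma}\label{lem:decompose}
In polynomial time we can compute at most $n$ shallow instances $(G_i,L_i,r_i)$, each a contraction of $G$, with $\sum_i\opt(G_i)\le\opt(G)$ and $\sum_i w(L_i)\le w(L)$. Any solutions $S_i$ of these instances can be combined into a solution of $G$ of weight at most $\sum_i w(S_i)+2\delta w(L)$.
\end{lemma}
\begin{proof}
Choose any root $r$. If $(G,L,r)$ is shallow, we stop. Otherwise take a cheap set $Z$, and put $I=\ins(Z)$ and $W=V\setminus(Z\cup I)$. No edge joins $I$ to $W$, so Lemma~\ref{lem:split} applies. Test whether $G_1$ is shallow, with the solution $L_1=L/(Z\cup W)$ and the new vertex as root.

If it is not, we get a set $Z'\subseteq I$ that is cheap in $G_1$. The set $Z\cup W$ is connected, contains $r$, and misses $Z'$, so it lies in a single face of $G[Z']$. Hence $\ins(Z')$ is the same in $G$ and in $G_1$. It follows that $Z'$ is cheap in $G$ and that $\ins(Z')$ is a proper subset of $I$. Replace $Z$ by $Z'$ and repeat. After at most $n$ rounds $G_1$ is shallow.

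We output $G_1$ and recurse on $G_2$, which has fewer vertices than $G$, with the solution $L/(Z\cup I)$. The bounds follow by induction from Lemma~\ref{lem:split} and from $w(Z)\le2\delta w(L_1)$.
\end{proof}

From now on $(G,L,r)$ is shallow. For a spanning tree $Y$ of $R(G)$, a vertex $v$, and a set $X\subseteq V$, let $d_Y(v,X)$ be the number of vertices of $X\setminus\{r\}$ on the path of $Y$ from $v$ to $r$.

\begin{lemma}\label{lem:trees}
In polynomial time we can compute a list $\mathcal Y$ of spanning trees of $R(G)$ such that, for every $X\subseteq V$, some $Y\in\mathcal Y$ satisfies
\[
\sum_{v\in L}w(v)\,d_Y(v,X)\le w(X)/\delta .
\]
\end{lemma}
\begin{proof}
We use vectors indexed by $V\setminus\{r\}$. Let $\ell_Y(u)$ be the total weight of the vertices of $L$ whose path to $r$ in $Y$ contains $u$. Consider the linear system
\[
y\ge0,\qquad y\cdot(\ell_Y-w/\delta)\ge1\quad\text{for all spanning trees $Y$ of $R(G)$.}
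\]
Given $y\ge0$, regard it as a length function on the vertices, and let $Y$ be a shortest-path tree towards $r$. The flow, multiplied by $1/\delta$, sends $w(v)$ units from each $v\in L\setminus\{r\}$ along paths of total length at most $y\cdot w/\delta$. Shortest paths do no worse, so $y\cdot\ell_Y\le y\cdot w/\delta$.

The system is thus infeasible, and we can find a violated inequality for any $y$ in polynomial time. The ellipsoid method~\cite{gls88} then produces an infeasible subsystem of polynomial size. Let $\mathcal Y$ consist of its trees. If the statement failed for some $X$, a large multiple of the indicator vector of $X\setminus\{r\}$ would satisfy this subsystem.
\end{proof}

Let $F$ consist of one rooted spanning tree for each component of $G[L]$. The terminals of a tree of $F$ form a \emph{group}; we ignore empty groups. The groups are neutral and partition $T$.

For $\theta\in(0,1]$, the \emph{pivot} of a tree of $F$ is the first vertex in its preorder at which the accumulated weight reaches $\theta$ times the weight of the tree. For uniformly random $\theta$, a tree of positive weight picks its pivot with probability proportional to weight. Each pair $(Y,\theta)$ with $Y\in\mathcal Y$ defines a \emph{candidate order} on $T$. We sort the groups by the position of their pivots in the preorder of $Y$, and we sort each group by the preorder of its own tree. As $\theta$ varies there are only $O(n)$ choices of pivots, so all candidate orders can be listed in polynomial time.

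\subsection{The dynamic program for a fixed order}

Fix a candidate order, and let $q=c/\delta^3$ for a sufficiently large absolute constant $c$. A \emph{state} is a pair $(\mathcal P,\lambda)$. Here $\mathcal P$ is a partition of a set of at most $q$ vertices into \emph{blocks}, and
\[
\lambda\colon T\to\mathcal P\cup\{\done,\unseen\}
\]
is a labeling with at most $q$ breaks. A terminal is \emph{seen} if its label is not \unseen. States are derived, at a cost, by the following rules. A rule may be applied only if its result is again a state.

\begin{description}
\item[Start] At cost $0$ we may create a state with no seen terminal and with either no block, one block $\{v\}$, or one block $\{u,v\}$ where $uv\in E$. For a terminal $t$, we may also create at cost $0$ the state whose only block is $\{t\}$ and whose only seen terminal is $t$, labeled $\{t\}$. Finally, at the cost of the weight of a tree of $F$, we may create the state with no block in which the group of that tree is \done\ and all other terminals are \unseen.

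\item[Merge] Two states with disjoint sets of seen terminals may be combined, and their costs are added. We take the blocks of both states and repeatedly unite blocks that intersect. A terminal labeled by a block gets the new block containing it, and a terminal that is \done\ remains so.

\item[Relabel] A neutral set of seen terminals with a common label may be given any new common label other than \unseen, at no cost.

\item[Forget] A vertex $v$ may be removed from its block at additional cost $w(v)$, unless that block is $\{v\}$ and is in use as a label. An empty block disappears.
\end{description}

The \emph{final state} has no block, and all its terminals are \done.

\begin{lemma}\label{lem:sound}
Given a derivation of the final state, let $S$ be the set of vertices of all blocks and trees used in its start rules. Then $S$ is a solution, and $w(S)$ is at most the cost of the derivation.
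\end{lemma}
\begin{proof}
Every vertex that enters a block is eventually forgotten, and trees are paid for directly. This bounds $w(S)$. Every terminal becomes seen in a start rule, so $T\subseteq S$. By induction, each block of each state lies within one component of $G[S]$.

Let $K$ be such a component. For a state in the derivation, let $U$ be its set of seen terminals, and let $A\subseteq U$ be the set of terminals labeled by blocks contained in $K$. We claim that
\begin{equation}\label{eq:inv}
f(A\cup X)=f((K\cap U)\cup X)\qquad\text{for all }X\subseteq T\setminus U .
\end{equation}
For the start state of a tree, $A$ is empty and $K\cap U$ is empty or a group, so Lemma~\ref{lem:neutral}(a) applies. For the other start states $A=K\cap U$. Forgetting does not change $A$. Relabeling can only add a neutral set to $A$ or remove one from it, which preserves the left side of~\eqref{eq:inv}. For a merge, we apply~\eqref{eq:inv} to each of the two states in turn:
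\begin{align*}
f(A_1\cup A_2\cup X)&=f((K\cap U_1)\cup A_2\cup X)\\
&=f((K\cap U_1)\cup(K\cap U_2)\cup X).
\end{align*}
In the final state $A=\emptyset$ and $U=T$. Hence $f(K)=f(K\cap T)=0$.
\end{proof}

There are $n^{O(q)}$ states. Each possible application of a rule involves at most three states and is checked with at most one oracle call. No rule decreases the cost, so Knuth's version of Dijkstra's algorithm~\cite{k77} finds a cheapest derivation of every derivable state, together with its vertex set, in time $n^{O(q)}$.

\subsection{Analysis}

It remains to show that, for some candidate order, the final state has a derivation of cost at most $\opt+7\delta w(L)$. The objects in this subsection depend on an optimal solution $O$, and the algorithm never computes them.

\paragraph{A structured solution}
Let $X=O\cup L$, so that $w(X)\le2w(L)$. Take $Y\in\mathcal Y$ as in Lemma~\ref{lem:trees}, and let $k=1/\delta^2$. A vertex $v\in L$ is \emph{deep} if $d_Y(v,X)>k$. The deep vertices have total weight at most $2w(L)/(\delta k)=2\delta w(L)$.

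A tree of $F$, and likewise its group, is \emph{deep} if its pivot is deep. For random $\theta$, the expected weight of the deep trees equals the weight of the deep vertices. We fix a $\theta$ for which the deep trees weigh at most $2\delta w(L)$, and we use the order defined by $(Y,\theta)$. Let $T^\circ$ be the union of the groups that are not deep.

Let $S_0$ consist of $O$, the deep vertices, and the vertices of the deep trees. Extend $F[S_0]$ to a forest $Q$ that has a spanning tree for each component of $G[S_0]$. We call these the \emph{$Q$-trees}. Since $S_0$ is a solution, every $Q$-tree is neutral. Moreover, each deep tree lies within one $Q$-tree. Lemma~\ref{lem:neutral}(a) therefore gives the following.

\begin{observation}\label{obs:qtree}
The terminals of $T^\circ$ in any $Q$-tree form a neutral set.
\end{observation}

Let $J=F\cup Q$. This plane graph has vertex set $X$, and $J[S_0]=Q$. Let $R'$ be the graph $R(J)$ with the vertices of $S_0$ deleted. Apply Lemma~\ref{lem:kpr} to $R'$. Obtain $S$ from $S_0$ by adding every vertex of $X\setminus S_0$ that has a neighbor in $R'$ outside its own part. Since $X\setminus S_0\subseteq L$, some outcome satisfies
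\begin{equation}\label{eq:weight}
w(S)\le\opt+5\delta w(L),
\end{equation}
and we fix it. A walk in $R'$ that avoids $S$ cannot leave its part, which proves the next statement.

\begin{observation}\label{obs:close}
If two faces of $J$ are joined by a walk in $R'$ that avoids $S$, then their distance in $R'$ is at most $\Delta=O(1/\delta)$.
\end{observation}

\paragraph{A hierarchy of disks}
Next we place $J$ in a triangulation of small radius.

\begin{lemma}\label{lem:triangulation}
There is a plane triangulation $M\supseteq J$ in which every vertex is within distance $2k+2$ of $r$. It contains a tree $Y'$ through the pivots of all trees that are not deep, and these pivots have the same preorder in $Y'$ as in $Y$.
\end{lemma}
\begin{proof}
Take $r$ together with the paths of $Y$ from all non-deep vertices of $L$ to $r$. In this tree, contract every edge that has no end in $X\cup\{r\}$, and call the result $Y'$. The contractions do not affect $J$ or the relative preorder of the uncontracted vertices. A path of $Y'$ from $r$ has at most $k$ further vertices of $X$, and it has no two consecutive nodes outside $X\cup\{r\}$. Hence $Y'$ has depth at most $2k+1$. Every edge of $Y'$ has an end outside $X$, so $J\cup Y'$ is a simple plane graph.

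A vertex of $J$ that is not on $Y'$ is deep or belongs to $O$, so it is in $S_0$. Deleting the vertices of $Y'$ from $J\cup Y'$ therefore leaves a subforest of $Q$. It follows that every face of $J\cup Y'$ has a vertex of $Y'$ on its boundary. Indeed, a forest does not separate the sphere, so a face whose boundary lay in this subforest would contain $r$.

In each face in turn, choose a vertex of $Y'$ and join it to all other vertices of the face that are not yet its neighbors. Now every vertex is within distance $2k+2$ of $r$. Attach leaves to $r$ if there are fewer than four vertices, and add edges until the graph is a triangulation.
\end{proof}

We decompose $M$ along fundamental cycles, as in~\cite{lt79}. Fix a breadth-first tree of $M$ from $r$. Its fundamental cycles have at most $s=4k+5$ vertices. The edges outside the tree define a spanning tree of the dual graph, which we root at any triangle.

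For a triangle $\tau$, let $\Omega_\tau$ be the union of the closed triangles in its subtree. If $\tau$ is not the root, then $\Omega_\tau$ is a closed disk bounded by a fundamental cycle $C_\tau$. For the root, $\Omega_\tau$ is the sphere and $C_\tau$ is empty. Let $I_\tau$ be the set of vertices in $\Omega_\tau$ that are not on $C_\tau$. Let $B_\tau$ consist of the vertices of $\tau$ and of the cycles $C_\sigma$, where $\sigma$ ranges over the at most three children of $\tau$.

Thus $|B_\tau|\le3s+3$ and $V(C_\tau)\subseteq B_\tau$. The set $I_\tau$ is the disjoint union of $B_\tau\setminus V(C_\tau)$ and the sets $I_\sigma$. An edge with an end in $I_\sigma$ lies in $\Omega_\sigma$.

Deep groups may appear anywhere in the order, regardless of where they are drawn. We therefore process each of them together with its \emph{host}, the last terminal of $T^\circ$ that precedes it. The deep groups without a host form an initial interval of the order. Let $U_\tau$ consist of $T^\circ\cap I_\tau$ and all deep groups whose host is in $I_\tau$.

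\begin{lemma}\label{lem:seen}
The set $U_\tau$ is a union of $O(s)$ intervals of the order.
\end{lemma}
\begin{proof}
By the definition of hosts, it suffices to show that membership in $I_\tau$ has $O(s)$ breaks along $T^\circ$. Lemma~\ref{lem:contour}, applied to $F$ and $\Gamma=C_\tau$, bounds the breaks inside groups. At most $s$ trees meet $C_\tau$, and they account for at most $2s$ breaks between groups. Every other tree lies entirely on the same side of $C_\tau$ as its pivot. So the remaining breaks are also breaks in the sequence of pivots, and Lemma~\ref{lem:contour}, applied to $Y'$, bounds their number.
\end{proof}

\paragraph{Labelings with few breaks}
Let $J_\tau$ be the subgraph of $J$ induced by the vertices of $S$ in $\Omega_\tau$. A $Q$-tree is \emph{closed} at $\tau$ if all its vertices are in $I_\tau$. A terminal of $T^\circ\cap I_\tau$ is \emph{open} if its $Q$-tree is not closed.

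Consider a labeling $\mu$ of $T^\circ$ that is \unseen\ exactly outside $I_\tau$, and whose other labels are components of $J_\tau$ or \done. We call it \emph{faithful} at $\tau$ if
\begin{itemize}
\item every open terminal is labeled by the component that contains it, and
\item $\mu$ is constant on every closed $Q$-tree.
\end{itemize}
An \emph{inner break} is a break between two terminals of the same group. The following lemma is the core of the argument.

\begin{lemma}\label{lem:faithful}
For every triangle $\tau$ there is a faithful labeling $\mu_\tau$ with $O(s\Delta)$ inner breaks, such that every component used as a label meets $C_\tau$.
\end{lemma}
\begin{proof}
At the root, label every terminal of $T^\circ$ by \done. Otherwise write $C=C_\tau$ and $\Omega=\Omega_\tau$. The faces of $J\cup C$ inside $\Omega$ are called \emph{cells}. A \emph{border cell} is one that is incident with an edge of $C$; there are at most $s$ of them. Every cell is contained in a face of $J$. Any cell that is not a border cell has its whole boundary in $J$, so it is itself a face of $J$.

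Let $N$ be the subgraph of $R(J\cup C)$ induced by the cells and by the vertices of $X\setminus S_0$ in $\Omega$. Its drawing lies in $\Omega$ and is disjoint from $Q$. The \emph{anchors} are the border cells and the vertices of $N$ on $C$, at most $2s$ in all. Form an auxiliary graph on the anchors by joining those at distance at most $2\Delta+2$ in $N$. Choose a spanning tree of each of its components, and represent each chosen edge by a shortest path in $N$.

Let $\Gamma$ consist of these paths, the cycle $C$ with its edges subdivided at their midpoints, and a spoke from each midpoint to the node of the adjacent cell. We draw the spokes and the radial edges of a cell as one star inside that cell. Then $\Gamma$ has $O(s\Delta)$ vertices and edges, and together with $J$ (subdivided at the same midpoints) it forms a plane graph.

\medskip\noindent
\emph{Claim. Open terminals in the same face of $\Gamma$ belong to the same component of $J_\tau$, and this component meets $C$.}
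\medskip

Let $t$ and $t'$ be open terminals in a face $\varphi$ of $\Gamma$. Follow $Q$ from $t$ until it first reaches $C$, at a vertex $c\in S_0$. This path is in $J_\tau$, and apart from $c$ it lies in $\varphi$. Define $c'$ from $t'$ in the same way. Suppose that $c$ and $c'$ are in different components of $J_\tau$. There is a curve $\alpha$ from $c$ to $c'$ whose interior lies in $\varphi$. We will find a path of $\Gamma$ that must cross it.

Consider the part of the drawing of $J[S]$ inside $\Omega$, and take a thin neighborhood of the component that contains $c$. Its boundary contains an arc $\beta$ that separates $c$ from $c'$ in $\Omega$. The ends of $\beta$ lie on edges $e$ and $e'$ of $C$, one on each of the two arcs of $C$ between $c$ and $c'$. Let $a$ and $a'$ be the border cells at $e$ and $e'$. The arc $\beta$ meets no vertex, and each edge of $J$ that it crosses has an end outside $S$. Replacing every crossing by such an end gives a walk in $N$ from $a$ to $a'$ that avoids $S$.

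We show that every cell $z$ on this walk is within distance $\Delta$ of an anchor in $N$. We may assume that $z$ is not a border cell, so it is a face of $J$. By Observation~\ref{obs:close}, there is a path of length at most $\Delta$ in $R'$ from $z$ to the face of $J$ containing $a$. We follow this path in $N$ until we reach an anchor. From a cell that is not a border cell, the path steps to a vertex of $N$. If this vertex is not on $C$, the next face of $J$ contains a cell incident with it. That cell is either a border cell, where we stop, or equal to the face. We do stop eventually, because the last face of the path contains the border cell $a$.

Consecutive cells of the walk thus have anchors at distance at most $2\Delta+2$ from each other. So $a$ and $a'$ are connected in the auxiliary graph. Hence $\Gamma$ contains a path from the midpoint of $e$ to the midpoint of $e'$ that uses only two spokes and edges of $N$. This path lies in the disk $\Omega$, and its ends alternate with $c$ and $c'$ along $C$, so it meets $\alpha$. But it avoids $c$ and $c'$, which are in $S_0$, and it avoids the face $\varphi$. This contradiction proves the claim.

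\medskip
Give each face of $\Gamma$ inside $\Omega$ the component of its open terminals as a label, or \done\ if it has none. Let $\mu_\tau$ give each terminal of $T^\circ\cap I_\tau$ the label of its face. A closed $Q$-tree is disjoint from $\Gamma$, so it lies in one face. Therefore $\mu_\tau$ is faithful. Lemma~\ref{lem:contour}, applied to $F$ and $\Gamma$, bounds the inner breaks.
\end{proof}

The labeling $\mu_\tau$ may still have many breaks between groups. We remove them by passing to a labeling $\red(\mu_\tau)$ of all of $T$. A deep group is \done\ if it is in $U_\tau$, and \unseen\ otherwise. A group on which $\mu_\tau$ is constant and different from \unseen\ becomes \done. All other groups keep their labels.

Outside the $O(s\Delta)$ groups on which $\mu_\tau$ is not constant, the new label depends only on membership in $U_\tau$. By Lemmas~\ref{lem:seen} and~\ref{lem:faithful}, $\red(\mu_\tau)$ has $O(s\Delta)=O(1/\delta^3)$ breaks. Let $\mathcal P_\tau$ be the partition of $S\cap V(C_\tau)$ by the components of $J_\tau$. From now on we identify a block with the component that defines it.

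\begin{lemma}\label{lem:derive}
For every $\tau$, the state $(\mathcal P_\tau,\red(\mu_\tau))$ has a derivation whose cost is $w(S\cap I_\tau)$ plus the weight of the deep trees whose groups are in $U_\tau$.
\end{lemma}
\begin{proof}
We use induction from the leaves. Merge the states of the children $\sigma$ of $\tau$, or take the empty start state if there are none. Then merge in the following start states:
\begin{itemize}
\item one for each vertex of $S\cap B_\tau$, in which the vertex is seen if and only if it belongs to $T^\circ\cap I_\tau$ (we call these seen terminals \emph{new});
\item one for each edge of $J$ with both ends in $S\cap B_\tau$;
\item one for each deep group whose host is new, from left to right.
\end{itemize}
The seen terminals are now those of $U_\tau$. Every edge of $J_\tau$ lies in some $J_\sigma$ or has both ends in $B_\tau$, and $J_\sigma$ meets the rest only on $C_\sigma$. So the blocks are now the nonempty intersections of $B_\tau$ with the components of $J_\tau$. Let $\lambda$ be the labeling obtained.

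Define a labeling $\mu$ of $T^\circ$ as follows. On $I_\sigma$ it is $\mu_\sigma$, with each component of $J_\sigma$ replaced by the component of $J_\tau$ containing it. A new terminal gets its own component, and the terminals outside $I_\tau$ are \unseen. This labeling has $O(s\Delta)$ inner breaks.

We check that $\mu$ is faithful at $\tau$. It is constant on every $Q$-tree that is closed at a child. Every other seen terminal is labeled by its own component. This covers the open terminals, and it also makes $\mu$ constant on the remaining closed $Q$-trees, because each of them is connected in $J_\tau$.

Call a non-deep group \emph{critical} if it meets $B_\tau$, or if one of $\mu$, $\mu_\tau$ and the $\mu_\sigma$ is not constant on it. There are $O(s\Delta)$ critical groups; let $W$ be their union. A non-deep group that is not critical lies inside some $I_\sigma$ or is disjoint from $I_\tau$. In the first case it is \done\ in both $\lambda$ and $\red(\mu_\tau)$, and in the second it is \unseen\ in both. The two labelings also agree on the deep groups. So only $W$ needs to change, and we relabel it in three steps.
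\begin{enumerate}
\item On $W$, the labeling $\lambda$ differs from $\mu$ only on whole groups that are \done\ in $\lambda$ and constant in $\mu$. Groups are neutral, so we can relabel them one at a time, until the labeling agrees with $\mu$ on $W$.

\item For each pair of distinct labels $a,b$, let
\[
D_{ab}=\{t\in T^\circ:\mu(t)=a,\ \mu_\tau(t)=b\}.
\]
Both labelings are faithful. Hence $D_{ab}$ consists of the terminals of $T^\circ$ in some closed $Q$-trees, and it is neutral by Observation~\ref{obs:qtree}. The set $D_{ab}\setminus W$ is a union of groups, so it is neutral too. By Lemma~\ref{lem:neutral}(a), $D_{ab}\cap W$ is neutral, and we relabel it from $a$ to $b$. After all pairs are treated, the labeling agrees with $\mu_\tau$ on $W$.

\item We relabel to \done\ each seen critical group on which $\mu_\tau$ is constant.
\end{enumerate}
The labeling is now $\red(\mu_\tau)$. Every block in use contains a vertex of $C_\tau$, so we may forget the vertices of $S\cap B_\tau$ that are not on $C_\tau$. This gives the required state at the required cost.

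Finally, we check that all intermediate pairs are states. Their blocks lie in $B_\tau$. During the merges, the breaks are those of the children, plus $O(1)$ for each new terminal and the interval of deep groups that follows it. During the relabeling, every break is a break of $\lambda$, an inner break of $\mu$ or $\mu_\tau$, or lies at an end of a critical group. All of these counts are $O(s\Delta)$, which is at most $q$ if $c$ is large enough.
\end{proof}

\begin{theorem}\label{thm:improve}
Let $G$ be a vertex-weighted planar graph, $f$ a proper function, and $L$ a solution. A solution of weight at most $\opt+9\delta\,w(L)$ can be computed in time $n^{O(1/\delta^3)}$.
\end{theorem}
\begin{proof}
Suppose first that the instance is shallow. Apply Lemma~\ref{lem:derive} to the root triangle, and then merge in the deep groups without a host, from left to right. This derives the final state at cost at most $w(S)+2\delta w(L)$, which by~\eqref{eq:weight} is at most $\opt+7\delta w(L)$. The algorithm runs the dynamic program for every candidate order and keeps the best result. By Lemma~\ref{lem:sound}, it finds a solution of at most this weight.

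In general, we do this for each instance of Lemma~\ref{lem:decompose} and combine the results, at an additional cost of at most $2\delta w(L)$.
\end{proof}

\section{The approximation scheme}\label{sec:approx}

Theorem~\ref{thm:improve} makes no assumption on the quality of $L$. We can therefore start from the trivial solution and apply it repeatedly.

\begin{theorem}\label{thm:main}
Let $G$ be a planar graph with $n$ vertices and nonnegative integer vertex weights, and let $f$ be a proper function, given by an oracle, that has a solution. For every $\eps\in(0,1]$, a solution of weight at most $(1+\eps)\opt$ can be computed deterministically in time $n^{O(1/\eps^3)}$, times a polynomial in the bit length of the weights.
\end{theorem}
\begin{proof}
Let $1/\delta=\lceil27/\eps\rceil$ and $L_0=V$. Obtain $L_{j+1}$ from $L_j$ by Theorem~\ref{thm:improve}. Then $w(L_{j+1})\le\opt+(\eps/3)\,w(L_j)$, and so
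\[
w(L_j)\le\frac{\opt}{1-\eps/3}+3^{-j}w(V)\le(1+\eps/2)\,\opt+3^{-j}w(V).
\]
After $O(\log(2+w(V)/\eps))$ rounds the last term is less than $\eps/2$. If $\opt\ge1$, this proves the bound. If $\opt=0$, then $w(L_j)$ is an integer less than $1$, so it is $0$.
\end{proof}

The original setting of Goemans and Williamson is a special case. Subdivide each edge by a vertex that carries its weight, and extend $f$ by giving a set $A$ the value $f(A\cap V)$. The graph stays planar and the function stays proper.

\begin{corollary}
Theorem~\ref{thm:main} also holds with weights on the edges, or on both edges and vertices.
\end{corollary}

\subsection{Extension to feedback problems}

Suppose that the edges of a plane graph $H$ are oriented and labeled by elements of an abelian group. We need only to add and negate elements and to test for zero, so the group may be exponentially large or infinite. Traversing an edge against its orientation negates its label. A cycle, which need not follow the orientations, is \emph{non-null} if its labels have a nonzero sum. The reduction below is of the kind used in~\cite{m13,by12}.

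\begin{corollary}\label{cor:group}
There is a PTAS for finding a minimum-weight set of vertices that meets all non-null cycles of a planar graph labeled by an abelian group.
\end{corollary}
\begin{proof}
We may assume that $H$ is connected. The \emph{charge} of a face is the sum of the labels along its boundary, traversed with the face on the left. The charges sum to zero. The sum along a cycle is, up to sign, the total charge on one side of it.

Let $G=R(H)$, where face nodes have weight zero. Put $f(A)=1$ if the faces in $A$ have nonzero total charge. This function is proper. Let $\Phi$ be the set of face nodes, which can be added to any solution for free. By Theorem~\ref{thm:main}, it suffices to show that $X\subseteq V(H)$ meets all non-null cycles if and only if $X\cup\Phi$ is a solution.

Suppose that $X\cup\Phi$ is a solution, and let $C$ be a cycle of $H-X$. Each component of $G[X\cup\Phi]$ has charge zero and lies on one side of $C$. So $C$ is null.

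Conversely, suppose that all cycles of $H-X$ are null, and let $A$ be the set of faces in a component of $G[X\cup\Phi]$. An edge of $H$ with a face of $A$ on exactly one side has no end in $X$. Direct each such edge so that $A$ is on its left. These edges decompose into directed cycles of $H-X$, and their labels sum to the charge of $A$. That charge is therefore zero.
\end{proof}

For example, subset feedback vertex set asks to hit all cycles through a given set of special vertices. We obtain it by giving each edge at a special vertex its own basis vector of $\mathbb Z_2^m$, and all other edges the label zero. Labeling every edge by $1\in\mathbb Z_2$ gives odd cycle transversal.

\section{APX-hardness beyond proper functions}\label{sec:hard}

The primal-dual method achieves ratio $2$ for edge weights on a larger class of functions~\cite{wgmv95}. A function with $f(\emptyset)=f(V)=0$ is \emph{uncrossable} if $f(A)=f(B)=1$ implies that $f(A\cap B)=f(A\cup B)=1$ or $f(A\setminus B)=f(B\setminus A)=1$. We record a simple reduction showing that planarity is of no use for this class, because a hard instance can be hidden in the function.

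\begin{observation}
For symmetric uncrossable functions, the edge-weighted problem is APX-hard even when $G$ is a matching.
\end{observation}
\begin{proof}
In tree augmentation we are given a rooted tree and weighted links between its nodes. We must choose a cheapest set of links such that, for every node $x$ other than the root, some chosen link has exactly one end in the subtree of $x$. This problem is APX-hard~\cite{kkl04}.

Given a feasible instance, let $G$ have one edge for each link, with private copies of its two ends. Let $A_x$ be the set of copies of nodes in the subtree of $x$. Put $f(A)=1$ if $A$ or its complement is $A_x$ for some non-root node $x$. The feasible edge sets are exactly the feasible sets of links.

Any two sets $A,B$ of value $1$ are nested, are disjoint, or cover all vertices. In the first case their intersection and union are $A$ and $B$. In the other two cases their differences are $A$ and $B$, or the complements of $A$ and $B$. So $f$ is uncrossable.
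\end{proof}

For proper functions, no scheme can be polynomial in $1/\eps$ unless P${}={}$NP, since planar Steiner tree is strongly NP-hard~\cite{gj77}. We do not know whether the exponent of $n$ in Theorem~\ref{thm:main} can be made independent of $\eps$.

\end{document}
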